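\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\sC}{\mathcal C}\newcommand{\sI}{\mathcal I}
\newcommand{\sL}{\mathcal L}\newcommand{\sO}{\mathcal O}
\newcommand{\sU}{\mathcal U}\newcommand{\sW}{\mathcal W}
\newcommand{\fu}{\mathfrak u}\newcommand{\one}{\mathbf 1}
\newcommand{\h}{\mathsf h}\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\ideal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Mot}{Mot}\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Tot}{Tot}
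\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Thomason's problem for arbitrary stabilizers]{A valuative criterion for equivariant descent and Thomason's completion problem for arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Equivariant $K$-theory, completion theorem, localizing motives}
\subjclass[2020]{Primary 19E08, Secondary 19D55, 14L30}
\maketitle

\begin{quote}\emph{Abstract.}
Thomason's completion statement can fail for the $K$-theory of perfect complexes when a stabilizer contains the additive group. We determine what replaces it. For a reductive group $G$ in characteristic zero, we give a valuative condition on fixed points which is necessary and sufficient for all localizing invariants, completed or not, to descend along a suitably pointed smooth $G$-variety. Consequently, for arbitrary stabilizers and singularities, completed equivariant $K$-theory is computed by a bar construction made from one-parameter unipotent subgroups, and uncompleted equivariant $K$-theory is computed from commutative stabilizers. Over any base, we also prove Thomason's original statement for arbitrary stabilizers, with finite coefficients prime to the residue characteristics.
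\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
Let a reductive group $G$ act on a scheme $X$. Motivated by the theorem of Atiyah and Segal \cite{AS}, Thomason \cite{Th} asked whether the map
\begin{equation}\label{eqn:Thomason}
K_G(X)^{\wedge}_{I_G}\to \Tot K(G^\bullet\times X)
\end{equation}
is an equivalence. Its source is the derived completion at the augmentation ideal of the representation ring $R(G)$, and its target is the $K$-theory of the bar construction. Krishna and Nath \cite[Thm.~1.1]{KN} solved this problem for coherent sheaves, integrally for special groups and rationally for all groups. Related results for the Borel construction are in \cite{CJ}, \cite{Kr} and \cite{TVdB}.

Perfect complexes on singular schemes behave differently. Suppose the characteristic is zero and the stabilizers are nice, that is, their identity components are tori. Then the completion theorem holds for homotopy $K$-theory by \cite[Thm.~1.6]{KN}, and for $K$-theory itself by a theorem of Elmanto, Kubrak and Sosnilo \cite{EKS}. The latter authors also showed that it fails for $G=SL_2$ and $X=G/\G_a\times\Spec\Q[\epsilon]/(\epsilon^2)$. For Hochschild homology it fails even for the smooth scheme $X=G/\G_a$, where the map on $\pi_0$ is $k[v]\to k[[v]]$. (Thus \cite[Thm.~1.10]{KN} needs an additional hypothesis.)

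These examples leave open whether a completion theorem exists for general actions. The bar construction is the \v{C}ech nerve of $[(X\times Y)/G]\to[X/G]$ for $Y=G$, so it is natural to ask which other varieties $Y$ compute equivariant $K$-theory. We answer this question in characteristic zero.

\subsection{Equivariant $K$-theory via descent along a $G$-variety}\label{sec:Main}
Let $k$ be a field of characteristic zero. Let $G$ be a split connected reductive $k$-group, with a split maximal torus $T$ and a Borel subgroup $B=TU$. A \emph{$G$-scheme} is a quasi-projective $k$-scheme with a $G$-action that admits a linearized ample line bundle. A \emph{localizing invariant} is an exact functor $E$ to spectra from the category $\Mot(BG)$ of localizing motives of $\Perf(BG)$-linear categories (see \S\ref{sec:Mot}). Examples are $K$, $KH$, $HH$, $HC$, $HC^-$ and $HP$, with any coefficients. We write $\sU(X)$ for the motive of $\Perf([X/G])$, and $E_G(X)=E(\sU(X))$.

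Fix a closed subgroup $D\subset T$. Let $J$ be the kernel of $R(G)\to R(D)$, and let $G_D\subset G$ be the common zero locus of the characters of the elements of $J$. Two cases matter most. For $D=1$, the ideal $J$ is $I_G$ and $G_D$ consists of the unipotent elements. For $D=T$ we have $J=0$ and $G_D=G$, so that nothing is completed. We choose generators $x_1,\dots,x_s$ of $J$ and let $\Kos=\bigotimes_i\one/x_i\in\Mot(BG)$.

\begin{thm}\label{thm:Main-0}
Let $X$ be a $G$-scheme, and let $Y$ be a smooth $G$-scheme with a $k$-point fixed by $D$. The following are equivalent.
\begin{enumerate}
\item For every localizing invariant $E$, the pull-back map
\[
E_G(X)^\wedge_J\to\Tot E_G(X\times Y^{\bullet+1})^\wedge_J
\]
is an equivalence.
\item $\Kos\otimes\,\sU(X)$ lies in the thick tensor ideal generated by $\sU(Y)$.
\item Let $V\supset k$ be a discrete valuation ring. If $g\in G_D(V)$ fixes a point of $X(V)$, then $g$ fixes a point of $Y(V')$ for some discrete valuation ring $V'$ dominating $V$.
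\end{enumerate}
When these hold, the descent statement (1) also holds with any $\Perf([X/G])$-linear category in place of $\Perf([X/G])$.
\end{thm}

\begin{remk}\label{remk:Main}
(1) For $D=1$, the hypothesis on $Y$ just says $Y(k)\neq\emptyset$. If $k$ is algebraically closed, $X=\Spec k$ and $D\in\{1,T\}$, it follows from (3), applied to the generic point of $D$.

(2) For $D=1$ and $Y=G$, condition (3) says that the stabilizers are nice. So the hypothesis used in \cite{EKS} and \cite{KN} is exactly the condition under which the analogue of \eqref{eqn:Thomason} is an equivalence for all localizing invariants.

(3) Topological equivariant $K$-theory is controlled by cyclic subgroups \cite{AHJM}. In the algebraic setting it is not enough that every element has a fixed point. Take $G=SL_2$ and $Y=G/T\sqcup G/(\pm U)$. Every geometric point of $G$ has a fixed point on $Y$. But an element of $G(V)$ that is regular semisimple generically and regular unipotent at the closed point has none.
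\end{remk}

\subsection{The completion theorem for arbitrary stabilizers}
Assume that $G$ is not a torus, and let $\fu^\circ=\mathrm{Lie}(U)\setminus\{0\}$. The group $\G_a$ acts on $X\times\fu^\circ$ by $t\cdot(x,\xi)=(\exp(t\xi)x,\xi)$. We let $X^\bullet_{G,u}$ be the \v{C}ech nerve of the resulting smooth cover
\[
[(X\times\fu^\circ)/\G_a]\to[X/G].
\]

\begin{thm}\label{thm:Main-1}
For every $G$-scheme $X$ and every localizing invariant $E$, pull-back gives an equivalence
\[
E_G(X)^\wedge_{I_G}\xrightarrow{\ \simeq\ }\Tot E(X^\bullet_{G,u}).
\]
\end{thm}

Each term of $X^\bullet_{G,u}$ is the quotient of an algebraic space by a single copy of $\G_a$. The $K$-theory of such a quotient is a twisted form of Bass's $K$-theory of nilpotent endomorphisms, to which it reduces for the trivial action on an affine scheme. Thus the subgroups $\G_a\subset G$ account for the entire failure of \eqref{eqn:Thomason}. They play the role that infinite virtually cyclic subgroups play in the Farrell--Jones conjecture \cite{FJ}.

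\subsection{Equivariant $K$-theory without completion}
The case $D=T$ gives a reduction to commutative stabilizers that needs neither completion nor homotopy invariance.

\begin{thm}\label{thm:Main-2}
Let $G=GL_n$. There is a smooth $G$-scheme $Y$ with commutative stabilizers such that
\[
E_G(X)\xrightarrow{\ \simeq\ }\Tot E_G(X\times Y^{\bullet+1})
\]
for every $G$-scheme $X$ and every localizing invariant $E$. The tower of partial totalizations is pro-constant, with a bound independent of $X$ and $E$.
\end{thm}

Both theorems apply to an arbitrary linear algebraic group $H$. One embeds $H$ in $G=GL_n$ and uses $[X/H]=[(G\times^HX)/G]$, together with the equality $I_H=\sqrt{I_GR(H)}$ of \cite[Cor.~6.1]{EG}.

\subsection{Thomason's problem in arbitrary characteristic}
Krishna and Nath ask in \cite[\S1.7]{KN} for an extension of their results on singular schemes to positive characteristic and to general actions. For finite coefficients they suggest that alterations of stacks would provide one. We obtain it without alterations.

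\begin{thm}\label{thm:Main-3}
Let a split connected reductive group $G$ over $\Z$ act on a quasi-compact scheme $X$ with a linearized ample line bundle.
\begin{enumerate}
\item If the integer $m$ is invertible on $X$, then
$K_G(X,\Z/m)^\wedge_{I_G}\simeq\Tot K(G^\bullet\times X,\Z/m)$.
\item If $X$ is an $\F_p$-scheme, then
$(K_G(X)[1/p])^\wedge_{I_G}\simeq\Tot\,(K(G^\bullet\times X)[1/p])$.
\end{enumerate}
The same holds for $KH$. Part (1) is false in general for $m=p$ and $X$ over $\F_p$.
\end{thm}

Earlier results for $K$-theory with finite coefficients treat toric varieties, nice stabilizers in characteristic zero \cite[Cor.~1.7]{KN}, and diagonalizable groups \cite{CJP}. A general statement for $KH$ also appears in \cite{CJP}, but see \cite[Rem.~1.8]{KN}.

\subsection{Future direction}
We do not know a replacement for \eqref{eqn:Thomason} with $p$-primary coefficients in characteristic $p$. We also do not treat smooth covers of $[X/G]$ that are not pulled back from $BG$.

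\subsection{Layout of the paper}
We use the language of nilpotence from \cite{MNN}, recalled in \S\ref{sec:Mot}. The proof of Theorem~\ref{thm:Main-0} is divided by means of the reduced motive $N$ of the affine line. In \S\ref{sec:Red} we prove nilpotence modulo $N$, and the same argument proves Theorem~\ref{thm:Main-3} in \S\ref{sec:Coeff}. In \S\ref{sec:HH} we identify the valuative condition with nilpotence on the loop stack of $BG$. The relevance of unipotent loops to completion theorems was recognized in \cite{BZN}, \cite{Ch} and \cite{EKS}.

The main step is \S\ref{sec:Nil}, where we show that nilpotence on the loop stack implies nilpotence in motives after tensoring with $N^{\otimes2}$. Its use of trace-class maps and infinitesimal neighborhoods is inspired by Efimov's computations of morphisms of localizing motives \cite{Ef}. We assemble the results in characteristic zero in \S\ref{sec:Proofs}.

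\subsection{Notations}
$K$-theory is non-connective, functors on sheaves are derived, and $\Hom$ is a mapping spectrum. We write $\one/x$ for the cofiber of an endomorphism $x$ of the unit, and $\ideal{A,A',\dots}$ for the thick tensor ideal generated by the listed objects. Hochschild and negative cyclic homology are taken over $\Q$ in the proofs.

\section{Motives over a classifying stack}\label{sec:Mot}
This section collects the formal results that we need. Let $\Lambda$ be a field or $\Z[1/\ell]$, and let $H$ be a smooth affine group over $\Lambda$.

\subsection{Review of localizing motives}
Let $\sU$ be the universal localizing invariant of small $\Perf(BH)$-linear stable categories that preserves filtered colimits, and let $\Mot(BH)$ be its target (see \cite{BGT} and \cite[\S5]{HSS}). The category $\Mot(BH)$ is stable and presentably symmetric monoidal, $\sU$ is symmetric monoidal, and $\Hom(\one,-)$ is $K$-theory. For $f\colon BH'\to BH$, restriction of scalars $f_*$ is right adjoint to the symmetric monoidal base change $f^*$, and it satisfies the projection formula. The motive of a stack over $BH$ is that of its perfect complexes. It is a commutative algebra.

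In characteristic zero, the quotient stacks of quasi-projective schemes by linearized actions are perfect. Hence fiber products over $BH$ correspond to tensor products of motives \cite[Cor.~3.22, Thm.~4.7]{BZFN}.

Let $H$ act on a smooth quasi-projective $\Lambda$-scheme $P$, and let $Z\subset P$ be an invariant closed subscheme. Let $Z_m$ be defined by the $m$-th power of its ideal. We have $\Perf([P/H])=D^b\Coh([P/H])$. Localization for coherent sheaves and the Artin--Rees lemma therefore give a cofiber sequence
\begin{equation}\label{eqn:Support}
M\to\sU(P)\to\sU(P\setminus Z),\qquad M=\colim_m M_m,\quad M_m=\sU(D^b\Coh([Z_m/H])).
\end{equation}
Here $M$ is the motive of the perfect complexes supported on $Z$. The ring $K_0([Z_m/H])$ acts on $M_m$ by tensor product.

The \emph{Nil motive} $N$ is the cofiber of $\one\to\sU(\A^1)$, for the trivial action on $\A^1$.

\subsection{Nilpotence}
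Let $A$ be a commutative algebra in a stable symmetric monoidal category, and let $F$ be the fiber of $\one\to A$. Every $A$-module lies in $\ideal{A}$. We shall also use that a dualizable object $Q$ lies in $\ideal{Q^{\otimes 2}}$, being a retract of $Q\otimes Q^\vee\otimes Q$.

\begin{lem}\label{lem:Nilp}
An object $Q$ lies in $\ideal{A}$ if and only if $Q\otimes F^{\otimes r}\to Q$ is null for some $r$. In this case the tower $\{\Tot_n(Q\otimes A^{\otimes\bullet+1})\}_n$ is pro-constant with value $Q$, and it remains so after applying any exact functor.
\end{lem}
\begin{proof}
The fibers of $Q\to\Tot_n(Q\otimes A^{\otimes\bullet+1})$ form the tower $\{Q\otimes F^{\otimes n+1}\}$ by \cite[Prop.~2.14]{MNN}. If the given map is null, then all $r$-fold composites in this tower are null, and $Q$ is a retract of a partial totalization, which lies in $\ideal A$. Conversely, the objects for which the map is null for some $r$ form a thick tensor ideal containing $A$.
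\end{proof}

\begin{lem}\label{lem:Compl}
Let $A,Q\in\Mot(BG)$, with $A$ a commutative algebra. Then $\Kos\otimes Q\in\ideal A$ if and only if $E(Q)^\wedge_J\to\Tot E(Q\otimes A^{\otimes\bullet+1})^\wedge_J$ is an equivalence for every localizing invariant $E$.
\end{lem}
\begin{proof}
The values of $E$ are modules over $K(BG)=\Hom(\one,\one)$. Completion commutes with limits, and a map of modules becomes an equivalence after $J$-completion if and only if it does after tensoring with $\Kos$. The second condition thus says that $\lim_rE(Q_r)=0$ for all $E$, where $Q_r=\Kos\otimes Q\otimes F^{\otimes r}$. It follows from the first by Lemma~\ref{lem:Nilp}. Conversely, take $E=\colim_s\Hom(Q_s,-)$. The limit is then the endomorphism spectrum of the pro-object $\{Q_r\}$. If it vanishes, then $Q_r\to Q_0$ is null for some $r$.
\end{proof}

\begin{lem}\label{lem:Phantom}
Let $Q=\colim_mQ_m$ be a sequential colimit in $\Mot(BH)$. If $\phi\colon Q\to Q'$ is null on each $Q_m$, then $\phi\otimes\phi$ is null.
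\end{lem}
\begin{proof}
The map $1\otimes\phi\colon Q\otimes Q\to Q\otimes Q'$ is the colimit of a map of sequences $Q_m\otimes Q_m\to Q_m\otimes Q'$ whose terms are null. Comparing the telescope cofiber sequences, we see that its composite with the boundary map to $\Sigma\bigoplus_mQ_m\otimes Q'$ is null. Hence $1\otimes\phi$ lifts to $\bigoplus_mQ_m\otimes Q'$. The map $\phi\otimes1$ is null on this sum.
\end{proof}

\section{Reduction modulo the Nil motive}\label{sec:Red}
In this section we pass from $G$ to $D$ through a chain of solvable subgroups. The group $G$ is split connected reductive over $\Lambda$, and we treat three cases together:
\begin{enumerate}
\item[(a)] $\Lambda=k$ has characteristic zero, $D$ is arbitrary, and $C=\one$;
\item[(b)] $\Lambda=\Z[1/\ell]$ for a prime $\ell$, $D=1$, and $C=\one/\ell^2$;
\item[(c)] $\Lambda=\F_p$, $D=1$, and $C=\one[1/p]$.
\end{enumerate}
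Put $N'=N$ in case (a), and $N'=0$ otherwise. In all cases $R(G)$ is the ring of Weyl group invariants of $R(T)$, by \cite{Se}.

\subsection{The multiplicative and additive steps}
The first lemma is a twisted form of Bass's fundamental theorem.

\begin{lem}\label{lem:Gm}
Let $\chi\colon H\to\G_m$ be a smooth surjective character with kernel $H'$. Then $\one/(1-\chi)$ is a retract of $\sU(BH')$ in $\Mot(BH)$.
\end{lem}
\begin{proof}
Let $H$ act on $\PP^1$ through $\chi$, with invariant charts $\A_+$ and $\A_-$. As $[\G_m/H]=BH'$, the sequence \eqref{eqn:Support} and excision show that $\sU(BH')$ is the cofiber of $\sU(\PP^1)\to\sU(\A_+)\oplus\sU(\A_-)$. The bundles $\sO$ and $\sO(\infty)$ identify the source with $\one\oplus\one$. On each chart, both bundles are pulled back from $BH$. So the map is the matrix $\left(\begin{smallmatrix}1&1\\1&\chi^{\pm1}\end{smallmatrix}\right)$, followed by the sum of the unit maps $\one\to\sU(\A_\pm)$. These are split by the zero sections, and the matrix has cofiber $\one/(1-\chi)$.
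\end{proof}

\begin{lem}\label{lem:Ga}
Let $H$ act on $L=\A^1$ by affine transformations. In cases (b) and (c), assume that $H$ is an iterated extension of copies of $\G_a$. Then $C\in\ideal{\sU(L),N'}$ in $\Mot(BH)$.
\end{lem}
\begin{proof}
We use \eqref{eqn:Support} for $P=\PP^1=L\cup\{\infty\}$ and $Z=\{\infty\}$, and we write $\pi$ for the projections to $BH$. Let $\sL$ be $\sO(-1)$, twisted by a character so that it is equivariantly trivial at $\infty$. Put $z=1-[\sL]$. Since $\pi_*\sL=0$, the map $\pi_*(z\cdot-)\colon\sU(\PP^1)\to\one$ is a retraction of the unit. Let $f\colon M\to\one$ be its restriction. On $M_m$, the map $f$ depends only on the image $z_m\in K_0([Z_m/H])$ of $z$.

Let $\sI\subset\sO_{Z_m}$ be the nilpotent ideal of $\infty$. The bundle $\sL_m=\sL|_{Z_m}$ comes from a torsor under $1+\sI$ on $[Z_m/H]$. We use this to find a map $\eta$ out of $\one$, independent of $m$, such that $\eta f$ is null on each $M_m$.

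In case (a), the homomorphism $a\mapsto\exp(t\log a)$ produces a line bundle $\sL_m^t$ on $[Z_m/H]\times\A^1$, with fibers $\sO$ at $t=0$ and $\sL_m$ at $t=1$. The functor $\pi_*(\sL_m^t\otimes-)$ gives a map $M_m\to\sU(\A^1)$ whose composite with $\mathrm{ev}_0-\mathrm{ev}_1$ is $f|_{M_m}$. This difference factors through a map $N\to\one$. We let $\eta$ be the map from $\one$ to its cofiber.

In cases (b) and (c), we first note that $(1-[\sL'])^m=0$ for every line bundle $\sL'$ on $[Z_m/H]$. Indeed, the $\sI$-adic filtration of $\pi_*\sL'$ has $m$ graded pieces of rank one, and these are trivial representations. The claim follows from the exact Koszul complex of the surjection $\pi^*\pi_*\sL'\to\sL'$.

In case (b), the sheaf $1+\sI$ is uniquely $\ell$-divisible. So for every $j$ we can write $[\sL_m]=(1+w)^{\ell^j}$ with $w^m=0$. Taking $j$ large shows that $z_m$ is divisible by $\ell^2$. In case (c), we have $\sL_m^{\otimes q}\cong\sO$ for a power $q$ of $p$. Hence $z_m$ is killed by $\sum_{i<q}[\sL_m]^i$, which is $q$ plus a nilpotent element. So $z_m$ is killed by a power of $p$. In both cases we take for $\eta$ the canonical map $\one\to C$.

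By Lemma~\ref{lem:Phantom}, $(\eta f)^{\otimes2}$ is null. Now pass to the Verdier quotient by $\ideal{\sU(L),N'}$. There $M\to\sU(\PP^1)$ is invertible, so $f$ is a split epimorphism and $\eta\otimes\eta=0$. We must deduce that $C=0$ in the quotient. In case (a), this holds because $\eta$ is invertible. In case (c), $\eta\otimes\eta$ is the unit of the algebra $C\otimes C=C$. In case (b), $\ell^2$ kills $C$, so $\eta\otimes 1_C$ is a split monomorphism. Hence $\eta=0$, which makes $\ell^2$ invertible on $\one$.
\end{proof}

\subsection{The reduction}
\begin{prop}\label{prop:Red}
In $\Mot(BG)$, one has $C\otimes\Kos\in\ideal{\sU(BD),N'}$.
\end{prop}
\begin{proof}
We repeatedly use the following transitivity. Let $H'\subset H\subset H''$, let $f\colon BH\to BH''$, and let $Q\in\Mot(BH'')$. If $f^*Q\in\ideal{\sU(BH'),N'}$ over $BH$, then $Q\otimes\sU(BH)\in\ideal{\sU(BH'),N'}$ over $BH''$. This follows by applying $f_*$, which satisfies the projection formula and preserves $\sU(BH')$-modules. The same holds without $N'$, and with several subgroups $H'$.

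Let $D'$ be a Weyl conjugate of $D$. Choose a chain $1=U_0\subset\dots\subset U_d=U$ of normal subgroups of $B$ whose successive quotients are root groups. Then $D'U_i$ acts on $D'U_i/D'U_{i-1}\cong\A^1$ by affine transformations. By Lemma~\ref{lem:Ga} and transitivity, $C^{\otimes d}\otimes\sU(B(D'U))$ lies in $\ideal{\sU(BD'),N'}$. We have $C\in\ideal{C^{\otimes d}}$, and $BD'\cong BD$ over $BG$. Therefore
\begin{equation}\label{eqn:Red}
C\otimes\sU(B(D'U))\in\ideal{\sU(BD),N'}.
\end{equation}

Next, let $\chi_1,\dots,\chi_e$ be a basis of the characters of $T/D'$, and put $\Kos_{D'}=\bigotimes_j\one/(1-\chi_j)\in\Mot(BB)$. Lemma~\ref{lem:Gm} and transitivity give $\Kos_{D'}\in\ideal{\sU(B(D'U))}$. The map $\Spec R(T)\to\Spec R(G)$ is finite and its fibers are Weyl orbits. So the zero locus of $JR(T)$ is the union of the loci $\Spec R(D')$. It follows that $\Kos$ lies in the ideal of $\Mot(BB)$ generated by the $\Kos_{D'}$. Indeed, in the rigid category generated by $\one$, thick ideals are determined by supports, and the support of a Koszul object is the preimage of its zero locus (\cite[Thm.~4.10]{Ba1} and \cite[Thm.~5.3]{Ba2}).

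By transitivity and \eqref{eqn:Red}, $C\otimes\Kos\otimes\,\sU(BB)$ lies in $\ideal{\sU(BD),N'}$. Finally, $R\Gamma(G/B,\sO)=\Lambda$, so push-forward makes $\one$ a retract of $\sU(BB)$.
\end{proof}

\section{The Hochschild realization}\label{sec:HH}
From here through \S\ref{sec:Proofs} we work in the setting of \S\ref{sec:Main}. The goal of this section is to interpret the valuative condition on the loop stack.

Write $L\mathcal X$ for the derived loop stack over $\Q$ of a stack $\mathcal X$. Since $G$ has a split form $G_\Q$, we have
\begin{equation}\label{eqn:Loop}
L(BG)=[G_\Q/G_\Q]\times_\Q\Spec HH(k),
\end{equation}
where $G_\Q$ acts by conjugation. Let $\iota\colon G\to[G/G]\to L(BG)$ be the natural affine map. For a $G$-scheme $Z$, the pull-back of $L[Z/G]$ along $\iota$ is a derived scheme with classical truncation
\[
I_Z=\{(g,z)\in G\times Z: gz=z\}.
\]

We use the categorified Chern character of To\"en--Vezzosi and Hoyois--Scherotzke--Sibilla \cite{HSS}. It is an exact symmetric monoidal functor
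\[
\h\colon\Mot(BG)\to D_{\rm qc}(L(BG))
\]
with the following properties.
\begin{enumerate}
\item[(h1)] $R\Gamma(L(BG),\h Q)\simeq HH(Q)$, naturally in $Q$.
\item[(h2)] $\h\,\sU(Z)$ is the push-forward of $\sO_{L[Z/G]}$.
\item[(h3)] $\iota^*\h$ sends the endomorphism of $\one$ defined by $x\in R(G)$ to the character of $x$.
\end{enumerate}
Properties (h1) and (h2) are the Riemann--Roch theorem \cite[Thm.~B]{HSSS} for $BG\to\Spec\Q$ and $[Z/G]\to BG$, combined with \cite[Thm.~4.7]{BZFN}. Property (h3) is the description of the Chern character as the trace of monodromy \cite[Thm.~D]{HSSS}.

Let $I_X^D$ be the part of $I_X$ over $G_D$. By \cite[Thm.~2.8]{Ry}, condition (3) of Theorem~\ref{thm:Main-0} says exactly that $I_X^D\times_GI_Y\to I_X^D$ is an $h$-cover. We shall use the theorem of Bhatt and Scholze \cite[Prop.~11.25]{BS} that $\sO_S\in\ideal{f_*\sO_{S'}}$ for every $h$-cover $f\colon S'\to S$ of noetherian schemes.

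\begin{prop}\label{prop:HH}
Consider the condition
\begin{equation}\label{eqn:HH-nilp}
\h(\Kos\otimes\,\sU(X))\in\ideal{\h\,\sU(Y)}.
\end{equation}
It implies condition (3) of Theorem~\ref{thm:Main-0}. The converse holds if $k$ is finitely generated over $\Q$.
\end{prop}
\begin{proof}
Assume \eqref{eqn:HH-nilp}, and let $g\in G_D(V)$ fix a point of $X(V)$. Pull back along $\iota\circ g$. The pull-back of $\h(\Kos)$ is a Koszul complex on zero elements, and the fixed point splits the unit of the pull-back of $\h\,\sU(X)$. So both have $V$ as a retract. Hence $V\in\ideal{R}$, where $R$ is the algebra of functions on the derived fixed scheme of $g$ in $Y_V$.

Suppose that there is no $V'$ as in (3). Specializations in a noetherian scheme are realized by discrete valuation rings. So no point of the generic fiber of the fixed scheme specializes into its special fiber. Thus $R=R_1\times R_2$, where a uniformizer $\varpi$ is invertible in $R_1$ and nilpotent in $R_2$. The $\varpi$-completion of every object of $\ideal R$ is then killed by a power of $\varpi$. This is false for $V$.

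Conversely, assume (3) and let $k$ be finitely generated. Put $R=\iota^*\h\,\sU(Y)$ and $Q=\h(\Kos\otimes\,\sU(X))$. We first show that $\iota^*Q\in\ideal R$ in $D(k[G])$. The object $\iota^*Q$ is the algebra of functions on a derived scheme with truncation $I_X^D$. Using a finite affine cover, it suffices to show that $S\in\ideal R$ for each affine open $\Spec S$ of this derived scheme.

Choose a finite presentation $\pi_0S=k[G][\underline y]/(\underline f)$, and let $S'$ be the Koszul algebra of $\underline f$ over $k[G][\underline y]$. There is a $k[G]$-algebra map $S'\to S$, so $S\in\ideal{S'}$. As $S'$ has finitely many non-zero homotopy groups, it lies in the ideal generated by $\pi_0S'=\pi_0S$. The map $I_Y\times_G\Spec\pi_0S\to\Spec\pi_0S$ is an $h$-cover, and the functions on its source form an $R$-algebra. The theorem of Bhatt and Scholze now gives $\pi_0S\in\ideal R$, as required.

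By the projection formula, $Q\otimes\iota_*\sO_G\in\ideal{\h\,\sU(Y)}$. It remains to see that $\sO_{L(BG)}\in\ideal{\iota_*\sO_G}$. The groups $HH_i(k)=\Omega^i_{k/\Q}$ vanish for large $i$, so \eqref{eqn:Loop} shows that $\sO_{L(BG)}\in\ideal{\sO_{[G/G]}}$. Moreover $\sO_{[G/G]}$ is a retract of $\iota_*\sO_G$, because $k$ is a summand of the regular representation of $G$.
\end{proof}

\section{Nilpotence on the Nil motive}\label{sec:Nil}
In this section we lift \eqref{eqn:HH-nilp} to motives. Let $\sW\subset\Mot(BG)$ be the thick subcategory generated by the motives of all $G$-schemes. It is closed under tensor products, and it contains $\Kos$ and $N$. Let $\Theta_m$ be the cofiber of $\one\to\sU(\Spec k[s]/(s^m))$, for the trivial action.

\subsection{Goodwillie's theorem}
We use the following result of Levy and Sosnilo \cite[Thm.~0.2 and \S2]{LS}. Let $\sC$ be the bounded derived category of an exact category whose Ext groups vanish above a fixed degree. Then there is a finite exact complex $0\to\sC\to\sC_0\to\dots\to\sC_n\to0$ of stable categories, spliced from localization sequences, in which each $\sC_i$ is the category of perfect modules over a connective ring spectrum.

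\begin{lem}\label{lem:Goodwillie}
Let $\phi\colon Q\to Q'$ be a map in $\Mot(BG)$ such that $Q'\in\sW$ and $\h\phi$ is null. Then $K_0(\Theta_m\otimes W\otimes\phi)=0$ for all $m\geq1$ and $W\in\sW$.
\end{lem}
\begin{proof}
We claim that the trace $K(\Theta_m\otimes W')\to HC^-(\Theta_m\otimes W')$ is an equivalence for $W'\in\sW$. We may assume $W'=\sU(Z)$ for a $G$-scheme $Z$. The category $\sC=\Perf([Z/G])$ is the bounded derived category of equivariant vector bundles. Their Ext groups vanish above $\dim Z$, since $G$ is linearly reductive. Tensor the resolution of $\sC$ with $\Q[s]/(s^m)\to\Q$. This reduces the claim to nilpotent extensions of connective $\Q$-algebras, where it is Goodwillie's theorem (\cite{Go}, \cite{DGM}).

Apply the claim to $W'=W\otimes Q'$. By naturality of the trace, it now suffices to show that $HC^-(\Theta_m\otimes W\otimes\phi)$ is null. As a spectrum with circle action, the reduced Hochschild homology of $\Q[s]/(s^m)$ has the form $\Q[S^1]\otimes V_m$ for a graded vector space $V_m$. This is the rationalization of \cite[Thm.~B]{HM}. The K\"unneth formula therefore gives a natural equivalence
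\[
HC^-(\Theta_m\otimes-)\simeq\big(\Q[S^1]\otimes V_m\otimes HH(-)\big)^{hS^1}\simeq\Sigma V_m\otimes HH(-).
\]
Finally, $HH(W\otimes\phi)=R\Gamma(\h W\otimes\h\phi)$ is null by (h1).
\end{proof}

\subsection{Nuclear maps}
We call $a\colon Q\to Q'$ \emph{$W$-nuclear} if it is homotopic to a composite
\[
Q\xrightarrow{1\otimes c}Q\otimes W\otimes Q'\xrightarrow{e\otimes1}Q'
\]
for some $c\in K_0(W\otimes Q')$ and $e\colon Q\otimes W\to\one$. We call it \emph{nuclear} if it is $W$-nuclear for some $W\in\sW$. The composite of a $W$-nuclear map with any map, on either side, is $W$-nuclear. The sum and the tensor product of a $W$-nuclear and a $W'$-nuclear map are $(W\oplus W')$-nuclear and $(W\otimes W')$-nuclear, respectively. The definition also gives the implication
\begin{equation}\label{eqn:Ghost}
a\text{ is $W$-nuclear and }K_0(W\otimes\phi)=0\ \Longrightarrow\ \phi a\text{ is null}.
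\end{equation}

\begin{lem}\label{lem:Graph}
If $P$ is smooth and projective in \eqref{eqn:Support}, then $M_m\to M$ is $\sU(Z_m)$-nuclear.
\end{lem}
\begin{proof}
Let $e$ be induced by the pairing $(\mathcal F,\mathcal E)\mapsto R\Gamma(Z_m,\mathcal F\otimes\mathcal E)$ between bounded coherent and perfect complexes. It takes values in $\Perf(BG)$, since $Z_m$ is proper. The graph $\Gamma\subset Z_m\times P$ of the inclusion is regularly embedded, since $P$ is smooth. Thus $\sO_\Gamma$ is an equivariant perfect complex supported on $Z_m\times Z$, and it defines $c\in K_0(\sU(Z_m)\otimes M)$. The resulting composite is the integral transform with kernel $\sO_\Gamma$. This is push-forward along $Z_m\to P$.
\end{proof}

For $Z_m=P$, the same pairing and kernel show that $\sU(P)$ is dualizable and self-dual.

\begin{lem}\label{lem:Nuclear}
Let $Y$ be a smooth $G$-scheme, and let $F$ be the fiber of $\one\to\sU(Y)$.
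\begin{enumerate}
\item $N$ is a sequential colimit of objects $N_m$ such that $N_m\to N$ is $\Theta_m$-nuclear.
\item $F$ is a sequential colimit of objects $F_m$ such that $F_m\to F$ is nuclear.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), take $P=\PP^1$ with the trivial action and $Z=\{0\}$. The push-forward maps $M_m\to\one$ and $M\to\one$ are split by $M_1=\one$. Let $M'_m$ and $M'=\colim M'_m$ be their fibers. The classes of $\sO$ and $\sO_Z$ identify $\sU(\PP^1)$ with $\one\oplus\one$, so \eqref{eqn:Support} gives $N\simeq\Sigma M'$. By Lemma~\ref{lem:Graph}, the map $M'_m\to M\to M'$ is $\sU(Z_m)$-nuclear. We have $\sU(Z_m)=\one\oplus\Theta_m$. On $M'_m\otimes\one$ the pairing $e$ is push-forward, and hence null. So the map is $\Theta_m$-nuclear, and we put $N_m=\Sigma M'_m$.

For (2), use equivariant resolution of singularities to write $Y=P\setminus Z$ with $P$ smooth and projective. Let $P_0$ be the cofiber of $\one\to\sU(P)$. It is dualizable, with $P_0^\vee\in\sW$. The octahedral axiom gives a fiber sequence $F\to M\xrightarrow{\rho}P_0$. Let $F_m$ be the fiber of $M_m\to P_0$, so that $F=\colim F_m$, and let $b\colon F_m\to F$ be the canonical map. The composite $a\colon F_m\to M$ is nuclear by Lemma~\ref{lem:Graph}, say with data $(W,e,c)$. We modify these data so that $c$ lifts to $W\otimes F$.

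The class $(1\otimes\rho)c$ corresponds to a map $\kappa\colon P_0^\vee\to W$. The composite $e(1\otimes\kappa)$ is adjoint to $\rho a=0$. Hence $e$ factors through $F_m\otimes W'$, where $W'\in\sW$ is the cofiber of $\kappa$. Replacing $W$ by $W'$, we may assume $(1\otimes\rho)c=0$. Then $c$ lifts to $K_0(W\otimes F)$, which gives a nuclear map $b'\colon F_m\to F$ lifting $a$. The difference $b-b'$ factors through $\Sigma^{-1}P_0$, whose identity map is nuclear. So $b$ is nuclear.
\end{proof}

\subsection{The detection theorem}
\begin{thm}\label{thm:Detect}
Let $X$ and $Y$ be $G$-schemes, with $Y$ smooth. If \eqref{eqn:HH-nilp} holds, then
\[
N^{\otimes2}\otimes\Kos\otimes\,\sU(X)\in\ideal{\sU(Y)}.
\]
\end{thm}
\begin{proof}
Let $F$ be as in Lemma~\ref{lem:Nuclear}. The maps $F^{\otimes r}\to\one\to\sU(X)$ induce
\[
\phi\colon Q=N\otimes\Kos\otimes F^{\otimes r}\to Q'=N\otimes\Kos\otimes\,\sU(X).
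\]
This factors through $Q'\otimes F^{\otimes r}\to Q'$. By \eqref{eqn:HH-nilp} and Lemma~\ref{lem:Nilp}, we can therefore fix $r$ such that $\h\phi$ is null.

The object $Q$ is the colimit of $Q_m=N_m\otimes\Kos\otimes F_m^{\otimes r}$. The identity of $\Kos$ is nuclear. By Lemma~\ref{lem:Nuclear}, each $Q_m\to Q$ is thus $(\Theta_m\otimes W_m)$-nuclear for some $W_m\in\sW$. Since $Q'\in\sW$, Lemma~\ref{lem:Goodwillie} and \eqref{eqn:Ghost} show that $\phi$ is null on every $Q_m$. By Lemma~\ref{lem:Phantom}, $\phi\otimes\phi$ is null.

Tensor $\phi\otimes\phi$ with $\sU(X)$ and compose with the multiplication $\sU(X)^{\otimes3}\to\sU(X)$. We find that $Q''\otimes F^{\otimes2r}\to Q''$ is null, where $Q''=(N\otimes\Kos)^{\otimes2}\otimes\sU(X)$. So $Q''\in\ideal{\sU(Y)}$. As $\Kos$ is dualizable, one copy of it can be removed.
\end{proof}

\section{The main results in characteristic zero}\label{sec:Proofs}
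We now prove the criterion and apply it to two families of subgroups.

\subsection{Proof of Theorem~\ref{thm:Main-0}}
Conditions (1) and (2) are equivalent by Lemma~\ref{lem:Compl}. The last assertion of the theorem follows from the same lemma, because the motive of a $\Perf([X/G])$-linear category is a $\sU(X)$-module. Applying $\h$ and Proposition~\ref{prop:HH}, we see that (2) implies (3).

Assume (3). All the data descend to a finitely generated subfield of $k$. Being an $h$-cover can be checked after extending the ground field, and (2) is preserved by such an extension. We may thus assume that $k$ is finitely generated. The fixed point gives a map $BD\to[Y/G]$ over $BG$, so $\sU(BD)\in\ideal{\sU(Y)}$. Proposition~\ref{prop:Red} yields $\Kos\in\ideal{\sU(Y),N}$, and hence
\[
\Kos\in\ideal{\Kos^{\otimes2}}\subset\ideal{\sU(Y),N^{\otimes2}}.
\]
Tensor this with $\Kos\otimes\,\sU(X)$. By Proposition~\ref{prop:HH} and Theorem~\ref{thm:Detect}, we get $\Kos^{\otimes2}\otimes\sU(X)\in\ideal{\sU(Y)}$. This implies (2). \qed

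\subsection{Families of subgroups}
\begin{prop}\label{prop:Family}
Let $S$ be an integral quasi-projective $k$-scheme, and let $H\subset G\times S$ be a closed subgroup scheme that is smooth over $S$. Assume the following.
\begin{enumerate}
\item The points $s\in S(k)$ for which $H_s$ contains a $G(k)$-conjugate of $D$ are dense in $S$.
\item For every discrete valuation ring $V\supset k$, each $g\in G_D(V)$ is $G(V')$-conjugate into $H_s(V')$, for some dominating discrete valuation ring $V'$ and some $s\in S(V')$.
\end{enumerate}
Then there is a projective birational map $S'\to S$ such that $Y=(G\times S')/H_{S'}$ is a smooth $G$-scheme and $\Kos\in\ideal{\sU(Y)}$.
\end{prop}
\begin{proof}
We run Chevalley's construction in families. Choose a finite-dimensional subspace $L\subset k[G]$, stable under right translations, such that the kernel $\sI$ of $L\otimes\sO_S\to\sO_H$ generates the ideal of $H$. It defines a rational map from $S$ to a Grassmannian $\Gr(L)$. Let $S'$ be a projective resolution of the closure of its graph, and let $\sI'\subset L\otimes\sO_{S'}$ be the tautological subbundle.

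The subbundle $\sI'$ contains the image of $\sI$, maps to zero in $\sO_{H_{S'}}$, and is stable under $H_{S'}$. Indeed, all three statements hold generically, and they extend by flatness. So $\sI'$ generates the ideal of $H_{S'}$, and its stabilizer is exactly $H_{S'}$. The smooth algebraic space $Y$ therefore has an equivariant monomorphism of finite type to $\Gr(L)\times S'$. This map is quasi-affine by Zariski's main theorem. Hence $Y$ is a $G$-scheme.

By (1), $Y$ has a $D$-fixed $k$-point, lying over the locus where $S'\to S$ is an isomorphism. In (2) we can lift $s$ to $S'$ after enlarging $V'$, by properness. Then $g$ fixes a point of $Y(V')$. We conclude by Theorem~\ref{thm:Main-0} with $X=\Spec k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-1}]
Take $D=1$, $S=\fu^\circ$ and $H_\xi=\exp(\G_a\cdot\xi)$. Condition (1) of Proposition~\ref{prop:Family} is clear. The map $G\times^BU\to G$ is proper, its image is the unipotent locus, and $G\to G/B$ is Zariski locally trivial. So a unipotent $g\in G(V)$ becomes conjugate over some $V'$ to $\exp(\xi)$, with $\xi\in\mathrm{Lie}(U)\otimes V'$. We can write $\xi=t\xi_0$ with $t\in V'$ and $\xi_0\in\fu^\circ(V')$. This proves (2).

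The stack $[Y/G]=S'\times B\G_a$ maps to $\fu^\circ\times B\G_a$ over $BG$. Hence $\Kos\in\ideal{\sU(\fu^\circ\times B\G_a)}$. By Lemma~\ref{lem:Compl}, the map in the theorem is an equivalence after completing the terms of its target. These terms are already complete, since $I_G$ acts on them through $K_0(BU)=\Z$, and thus by zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-2}]
Take $D=T$ and $\Kos=\one$. Let $S$ be the closure of the set of conjugates of the diagonal algebra, in the Grassmannian of $n$-dimensional subspaces of the matrix algebra $M_n$. The tautological bundle $\mathcal A$ on $S$ is a family of commutative unital subalgebras. By the Cayley--Hamilton theorem, $H=\mathcal A\cap(GL_n\times S)$ is a closed commutative subgroup scheme. It is smooth over $S$, being open in $\mathcal A$.

Condition (1) of Proposition~\ref{prop:Family} holds because $G(k)$ is dense in $G$. The projection $\mathcal A\to M_n$ is proper and its image contains the regular semisimple matrices. It is therefore surjective, which gives (2). The resulting $Y$ has commutative stabilizers, and $\one\in\ideal{\sU(Y)}$. Lemma~\ref{lem:Nilp} finishes the proof, with one exponent $r$ for all $X$ and $E$.
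\end{proof}

\section{Thomason's problem with coefficients}\label{sec:Coeff}
In this section we prove Theorem~\ref{thm:Main-3}. We let $\Lambda$ be $\Z[1/\ell]$ or $\F_p$. The stacks involved need not be perfect, so we first check the one K\"unneth formula that is needed.

\begin{lem}\label{lem:Kunneth}
Let $G$ act on a quasi-compact $\Lambda$-scheme $Z$ with a linearized ample line bundle. Then $\Perf([Z/G])\otimes_{\Perf(BG)}\Perf(\Lambda)\to\Perf(Z)$ is an equivalence.
\end{lem}
\begin{proof}
Write $\Lambda[G]$ as a filtered union of subrepresentations $L_i$ that are finite free over $\Lambda$. The right adjoint of $\mathrm{Ind}\Perf(BG)\to D(\Lambda)$ is conservative, preserves colimits and satisfies the projection formula. It sends $\Lambda$ to the ind-object $(L_i)$, since the cohomology of $G$ commutes with filtered colimits of representations. So $D(\Lambda)$ is the category of modules over the algebra $(L_i)$.

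The source of our functor is therefore generated by the objects of $\Perf([Z/G])$, with mapping spectra $\colim_i\Hom(\mathcal F,\mathcal F'\otimes L_i)$. Cohomology on $[Z/G]$ commutes with filtered colimits of uniformly bounded complexes. So this colimit is $\Hom(\mathcal F,\mathcal F'\otimes\Lambda[G])=\Hom_Z(\mathcal F,\mathcal F')$, and the functor is fully faithful. Its image contains the powers of an ample line bundle, which generate $\Perf(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main-3}]
Let $A=\sU(G)$, the motive of $\Spec\Lambda\to BG$. By Lemma~\ref{lem:Kunneth}, applied to each $X\times G^n$, the cosimplicial object $\sU(X)\otimes A^{\otimes\bullet+1}$ is the motive of the bar construction. The ideal $I_G$ acts by zero on its terms. Proposition~\ref{prop:Red} gives $C\otimes\Kos\in\ideal A$. Now Lemma~\ref{lem:Compl}, with $Q=C\otimes\sU(X)$, proves (2) for both $K$ and $KH$. For (1), we reduce to the case where $m=\ell$ is prime. Since $\one/\ell\in\ideal{\one/\ell^2}$, the same argument applies with $Q=\sU(X)/\ell$. The last assertion is shown by the following example.
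\end{proof}

\begin{exm}
Let $H=\Z/p\subset G=GL_2$ over $\F_p$, and let $X=G/H\times\Spec\F_p[\epsilon]$, where $\epsilon^2=0$. Then $[X/G]=BH\times\Spec\F_p[\epsilon]$. As $K_0(BH)=\Z$, the spectrum $K_G(X,\Z/p)$ is already $I_G$-complete. Its homotopy groups are countable, because $\Perf([X/G])$ has countably many objects and morphisms up to homotopy.

On affine $\F_p$-schemes, the relative theory $K(-[\epsilon],\epsilon)$ agrees with relative $TC$ by \cite{DGM}, so it satisfies \'etale descent \cite{GH}. Its totalizations along the covers $G/H\to BH$ and $\Spec\F_p\to BH$ thus agree. Hence $\Tot K(G^\bullet\times X,\Z/p)$ has $(K(\F_p[\epsilon],\epsilon)/p)^{hH}$ as a retract, for the trivial action of $H$.

The spectrum $K(\F_p[\epsilon],\epsilon)/p$ is a module over $K(\F_p)^\wedge_p=H\Z_p$, so it is a product of Eilenberg--MacLane spectra. Its homotopy groups $\pi_j$ are non-zero finite $p$-groups for infinitely many $j\geq0$, by \cite{HM}. So $\pi_0$ of the retract is $\prod_jH^j(H,\pi_j)$, which is uncountable. Thus \eqref{eqn:Thomason} is not an equivalence modulo $p$.
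\end{exm}

\end{document}
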